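\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\bn}{\mathbf n}

\begin{document}

\title{Squares in sumsets: the order of magnitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $SF(n)$ be the largest size of a subset of $\{1,\dots,n\}$ in which no non-empty subset has a square sum. Erd\H os, who asked for the size of $SF(n)$ in 1986, noted that $SF(n)\gg n^{1/3}$. Nguyen and Vu proved that $SF(n)\le n^{1/3}(\log n)^{O(1)}$. We show that $SF(n)=O(n^{1/3})$, which determines the order of magnitude.
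\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A$ of integers, put
$$S_A:=\Big\{\sum_{a\in B}a\ :\ \emptyset\ne B\subset A\Big\},$$
and call $A$ \emph{square-sum-free} if $S_A$ contains no square. We write $[x]$ for the set of integers between $1$ and $x$. The following question goes back to Erd\H os \cite{Erdos}.

\begin{question}\label{q:1}
How large can a square-sum-free subset of $[n]$ be?
\end{question}

Let $SF(n)$ be the largest possible size. The lower bound
\begin{equation}\label{eq:lower}
SF(n)\ge(2^{1/3}-o(1))\,n^{1/3}
\end{equation}
comes from a construction of Erd\H os.

\begin{example}
Take a prime $p\sim(n^2/2)^{1/3}$ and the largest $k$ with $kp\le n$ and $k(k+1)/2<p$. Then $k\sim(2n)^{1/3}$. Every non-empty subset sum of $\{p,2p,\dots,kp\}$ is divisible by $p$ and smaller than $p^2$, so none is a square.
\end{example}

Upper bounds came in several stages. Alon \cite{Alon} obtained $O(n/\log n)$, Lipkin \cite{Lipkin} obtained $n^{3/4+o(1)}$, and Alon and Freiman \cite{AF} obtained $n^{2/3+o(1)}$. S\'ark\"ozy \cite{Sarkozy} then reached
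$$SF(n)=O(\sqrt{n\log n}).$$
The correct exponent was found by Nguyen and Vu \cite{NV}. Building on work of Szemer\'edi and Vu \cite{SV}, they showed that
$$SF(n)\le n^{1/3}(\log n)^{O(1)}.$$
We also recall that an unpublished bound of the form $n^{1/3}(\log\log n)^{O(1)}$, based on Hooley's $\Delta$-function, has circulated with a computer formalization of the problem. We cannot give a reference for it, and nothing below depends on it.

Our result matches \eqref{eq:lower} up to a constant factor.

\begin{theorem}\label{thm:1}
There is an absolute constant $C$ such that $SF(n)\le Cn^{1/3}$ for all $n\ge1$. Consequently $SF(n)=\Theta(n^{1/3})$.
\end{theorem}

This is the case $p=1$ of the next statement, which removes all logarithms from the general form of the theorem in \cite{NV}.

\begin{theorem}\label{thm:p}
There is an absolute constant $C$ with the following property. If $n,p$ are positive integers and $A\subset[n/p]$ has at least $Cn^{1/3}$ elements, then $pz^2\in S_A$ for some positive integer $z$.
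\end{theorem}

Our method does not decide whether $SF(n)/n^{1/3}$ converges, or whether the constant in \eqref{eq:lower} is optimal.

\smallskip
\emph{Notation.} The expressions $f\ll g$ and $f=O(g)$ have the same meaning, and $f\asymp g$ means $f\ll g\ll f$. Implied constants may depend on $\ep$ when it appears. We put $e(x)=\exp(2\pi ix)$ and $\widehat f(\xi)=\int f(x)e(-\xi x)\,dx$, and $\|x\|$ is the distance from a real number $x$ to $\Z$. The functions $\tau,\varphi,\omega,\Omega$ are the usual arithmetic functions. In a fraction $c\bar q/h$, the bar denotes the inverse modulo $h$. In Sections \ref{sec:nt}--\ref{sec:frac}, the letter $p$ denotes a prime.

\section{The main ideas}\label{sec:ideas}

The overall plan is that of \cite{NV}: find a structure of rank at most two in $S_A$, and then find a square in that structure. Here neither step is allowed to lose more than a constant.

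For the first step we use the structure theorem of Conlon, Fox and Pham \cite{CFP}. It leads to the following lemma, in which $\ell$ is extended linearly to $\R^d$.

\begin{lemma}\label{lem:structure}
There is a constant $C_0\ge 1$ such that the following holds. Let $N\ge1$ and $A\subset[N]$, with $m:=|A|\ge C_0N^{1/3}$. Then there are $d\in\{1,2\}$, a homomorphism $\ell:\Z^d\to\Z$, a convex body $D=-D\subset\R^d$ and a point $y\in C_0D$ such that
\begin{enumerate}
\item[(i)] $\ell(x)\in S_A\cup\{0\}$ for all $x\in(y+D)\cap\Z^d$;
\item[(ii)] $0\le\ell\le C_0mN$ on $y+D$;
\item[(iii)] $\vol D\ge m^{d+1}/C_0$, and $(C_0/m)D$ contains $d$ linearly independent points of $\Z^d$;
\item[(iv)] $\ell(x)\ne0$ for all non-zero $x\in D\cap\Z^d$.
\end{enumerate}
\end{lemma}

The case $d=1$ is easy. When $d=2$, finding a square is a problem about the fractional parts of $\alpha z^2$, and the next lemma solves it.

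\begin{lemma}\label{lem:frac}
For every $0<\eta<1$ there is a constant $K$ such that the following holds. Let $\alpha,\gamma,H,Z$ be real numbers with $|\gamma|\le1/\eta$, $H\ge1$ and $Z\ge KH^2$. Suppose that
\begin{equation}\label{eq:dioph}
\|k\alpha\|>KH/Z^2\qquad\text{for all integers }1\le k\le KH^2 .
\end{equation}
Then some integer $z\in[Z,(1+\eta)Z]$ satisfies $\|\alpha z^2-\gamma/H\|\le\eta/H$.
\end{lemma}

The relation $Z\asymp H^2$ is exactly the limit of square-root cancellation in Weyl sums, as in Heilbronn's theorem \cite{Heilbronn}. Zaharescu \cite{Zaharescu} passed this limit for the problem of making $\|\alpha z^2\|$ small. Dietmann and Elsholtz \cite{DE} used his method to find squares in symmetric progressions of rank two, improving on Croot, Lyall and Rice \cite{CLR}. Those results do not place the square in a prescribed part of the progression, which is what we need.

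To prove Lemma \ref{lem:frac} we bound a sum of Weyl sums at the points $h\alpha$, with $h\ll H$. Such a Weyl sum is much larger than $\sqrt Z$ only when $h\alpha$ is very close to a fraction with a small denominator $r$. In that case $k=hr$ is a value of a certain linear form on a box in $\Z^2$. We are thus led to the divisors $r$ of $k$ in a dyadic interval, each weighted by a Gauss sum
$$G(a,r):=\sum_{x\bmod r}e(ax^2/r).$$
Counting these divisors with Hooley's $\Delta$-function \cite{Hooley,HT} loses only a power of $\log\log$, by the bound of Koukoulopoulos and Tao \cite{KT}. Some loss is unavoidable in that approach, because the mean value of $\Delta$ is unbounded (see \cite{FKT}).

We avoid the loss by combining two observations. First, each $h$ is the cofactor $k/r$ for only a few pairs $(k,r)$. We may therefore discard a set of $h$ of small density, and assume that $h$ has a normal number of prime factors at every scale. Several such divisors of $k$ can then lie in one dyadic interval only if they differ in small primes, or if $k$ has an unlikely factorization. Second, the Gauss sums carry signs which behave randomly, and these produce cancellation when $k$ has an unlikely factorization. If the box is very thin the signs need not be random, and we use short Kloosterman sums instead. The outcome is the main lemma of the paper.

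\begin{lemma}\label{lem:main}
Let $\delta=10^{-3}$ and let $X$ be sufficiently large. For $v=(i,j)\in\Z^2$, let $k(v)=k_1i+k_2j$ and $b(v)=b_1i+b_2j$ be integral forms with $k_1b_2-k_2b_1=\pm1$. Let $1\le J\le I$ satisfy
\begin{equation}\label{eq:sizes}
X^{1-\delta}\le IJ\le X^{1+\delta},\qquad X^{3-\delta}\le|k_1|I+|k_2|J\le X^{3+\delta}.
\end{equation}
Let $V$ be a set of coprime pairs $v=(i,j)$ with $|i|\le I$, $1\le|j|\le J$ and $k(v)\ge1$. Let $R,M\ge1$, and suppose that the map $(v,r)\mapsto k(v)/r$, defined for $v\in V$ and $r\mid k(v)$ with $R/2\le r\le2R$, takes values in $[X]$ and is at most $M$-to-one.

For $v\in V$, let $W_v$ be a $C^1$ function supported in $[\log(R/2),\log 2R]$, with $|W_v|,|W_v'|\le1$. Then for every positive integer $d$ and every $0<\kappa\le1$,
\begin{equation}\label{eq:main}
\sum_{v\in V}\Big|\sum_{\substack{r\mid k(v)\\(r,d)=1}}\frac{G(d\,b(v),r)}{\sqrt r}\,W_v(\log r)\Big|\ll\kappa^{-5/2}IJ+\kappa MX,
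\end{equation}
with an absolute implied constant.
\end{lemma}

\section{Tools from additive combinatorics}

The following is \cite[Theorem 1.5]{CFP} with $\beta=4$ and $\eta=1/3$. We have written the progression in that theorem as the image of a box, and decreased the constant to allow for rounding.

\begin{lemma}[Conlon--Fox--Pham]\label{lem:CFP}
There are constants $0<c_0<1$ and $d_0$ such that the following holds for large $m$. Let $A\subset[m^4]$ have $m$ elements and let $m^{1/3}\le s\le m^{2/3}$. Then there are $d\le d_0$, a homomorphism $\ell:\Z^d\to\Z$, a box $B\subset\Z^d$ containing $0$ with integer side lengths $w_1,\dots,w_d\ge1$, and sets $A'\subset\hat A\subset A$ such that
\begin{itemize}
\item $|A'|\le s$, $|\hat A|\ge m-c_0^{-1}s\log m$, and $\hat A\subset\ell(B)$;
\item $\ell$ is injective on $B':=\Z^d\cap\prod_i[0,c_0sw_i]$;
\item $S_{A'}\cup\{0\}$ contains a translate of $\ell(B')$.
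\end{itemize}
\end{lemma}

We also need some classical facts about convex bodies. Part (a) is due to van der Corput and Blichfeldt (see \cite[Chapter 3]{TV}). Part (b) is Auerbach's lemma. Part (c) follows by taking a vertex of the polytope of all representations.

\begin{fact}\label{fact:convex}
Let $D=-D$ be a convex body in $\R^d$, with associated norm $\|\cdot\|_D$.
\begin{enumerate}
\item[(a)] We have $|D\cap\Z^d|\ge2^{-d}\vol D$. If $D\cap\Z^d$ spans $\R^d$, then also $|D\cap\Z^d|\ll_d\vol D$.
\item[(b)] There are linear forms $f_1,\dots,f_d$ with $\max_Df_i=1$ such that $\|x\|_D\le\sum_i|f_i(x)|$ for all $x$.
\item[(c)] A point $\sum_a\theta_ax_a$, with $x_a\in\R^d$ and $0\le\theta_a\le1$, has such a representation in which at most $d$ of the $\theta_a$ lie strictly between $0$ and $1$.
\end{enumerate}
\end{fact}

\section{Tools from number theory}\label{sec:nt}

\emph{Gauss sums.} Let $(a,r)=1$ and $G(a,l;r):=\sum_{x\bmod r}e((ax^2+lx)/r)$. Then $|G(a,l;r)|\le\sqrt{2r}$. If $r=2^\nu r'$ with $r'$ odd, the classical evaluation gives
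\begin{equation}\label{eq:gauss}
G(a,r)=c_\nu(a,r')\leg a{r'}\sqrt r,\qquad|c_\nu(a,r')|\le\sqrt2 .
\end{equation}
Here $c_\nu(a,r')$ depends only on $\nu$ and on the classes of $a$ and $r'$ modulo $8$, and it is independent of $a$ when $\nu=0$. See \cite[Chapter 3]{IK}.

\smallskip
\emph{Character sums.} Burgess \cite{Burgess} proved that, for any modulus $q$ and any non-principal character $\chi$ modulo $q$,
\begin{equation}\label{eq:burgess}
\sum_{n\le x}\chi(n)\ll x^{1/2}q^{3/16+\ep}.
\end{equation}

\emph{Multiplicative functions.} We use Shiu's theorem \cite{Shiu} in the following form.

\begin{lemma}\label{lem:shiu}
Let $f$ be multiplicative with $0\le f\le\tau^A$. If $x^{1/10}\le y\le x$, $q\le y^{9/10}$ and $(a,q)=1$, then
$$\sum_{\substack{x-y<n\le x\\ n\equiv a\ (\mathrm{mod}\ q)}}f(n)\ll_A\frac yq\exp\Big(\sum_{p\le x,\ p\nmid q}\frac{f(p)-1}p\Big).$$
\end{lemma}

\emph{The double large sieve.} The next lemma is the two-dimensional case of \cite[Lemma 2.4]{BI}.

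\begin{lemma}\label{lem:dls}
Let $(\mathbf x)$ and $(\mathbf y)$ be finite families of points of $\R^2$, with $|x_i|\le X_i$ and $|y_i|\le Y_i$ for $i=1,2$. If $|a_{\mathbf x}|,|b_{\mathbf y}|\le1$, then
$$\Big|\sum_{\mathbf x,\mathbf y}a_{\mathbf x}b_{\mathbf y}\,e(\mathbf x\cdot\mathbf y)\Big|^2\ll(1+X_1Y_1)(1+X_2Y_2)\,\mathcal N_1\mathcal N_2 .$$
Here $\mathcal N_1$ counts the pairs $\mathbf x,\mathbf x'$ with $|x_i-x_i'|\le1/(2Y_i)$ for $i=1,2$, and $\mathcal N_2$ counts the pairs $\mathbf y,\mathbf y'$ with $|y_i-y_i'|\le1/(2X_i)$ for $i=1,2$.
\end{lemma}

The last two tools will be proved below.

\smallskip
\emph{A bilinear estimate.} The first handles thin boxes in Lemma \ref{lem:main}. Its proof follows Karatsuba's method \cite{Karatsuba} (see also \cite{BG}) and uses a counting argument of Heath-Brown \cite{HB}. Both are adapted to allow a large numerator $c$.

\begin{lemma}\label{lem:bilinear}
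Let $c$ and $q\ge1$ be coprime integers, let $P,N\ge 2$, and put $Q:=q+|c|/(PN)$. Suppose that
$$Q^{0.48}\le N\le Q^{0.52},\qquad\exp\big((\log Q)^{1/3}\big)\le P\le Q^{0.01}.$$
Let $\alpha_p,\beta_n$ have modulus at most $1$ and vanish unless $(p,q)=1$ and $(n,q)=1$, respectively. Then
$$\sum_{P<p\le2P}\ \sum_{N<n\le2N}\alpha_p\beta_n\,e\Big(\frac{c\bar q}{pn}\Big)\ll P^{9/10}N .$$
\end{lemma}

\emph{Divisors with random signs.} For a real completely multiplicative function $\chi$, put
$$\Delta(n,\chi):=\sup_W\Big|\sum_{r\mid n}\chi(r)W(\log r)\Big|,$$
where $W$ runs over the $C^1$ functions supported in an interval of length $2$ with $|W|,|W'|\le1$.

For odd primes $p$, take independent random variables $a_p$ and $\epsilon_p$, where $\P(a_p=a)=(1-1/p)p^{-a}$ for $a\ge0$ and $\epsilon_p=\pm1$ is uniform. Fix any numbers $\xi_p\in\{0,1,-1\}$. Put
$$\bn_y:=\prod_{2<p\le y}p^{a_p},$$
and let $\chi$ be completely multiplicative with $\chi(p)=\xi_p\epsilon_p$. We call this the \emph{random model}.

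\begin{lemma}\label{lem:delta}
For every $\ep>0$ and $y\ge2$ we have $\E\,\Delta(\bn_y,\chi)^2\ll_\ep(\log y)^\ep$, uniformly in the $\xi_p$.
\end{lemma}

This is a random analogue of the mean square estimate of La Bret\`eche and Tenenbaum \cite{BT} for a fixed character. The proof uses the moment method of Hall and Tenenbaum \cite{HT}.

\smallskip
We prove Lemma \ref{lem:structure} in Section \ref{sec:structure}, and Lemmas \ref{lem:bilinear} and \ref{lem:delta} in Sections \ref{sec:bilinear} and \ref{sec:delta}. The latter two give Lemma \ref{lem:main} in Section \ref{sec:main}, and Lemma \ref{lem:frac} follows in Section \ref{sec:frac}. Sections \ref{sec:one} and \ref{sec:two} deduce Theorem \ref{thm:p}.

\section{Proof of Lemma \ref{lem:structure}}\label{sec:structure}

The implied constants in this section do not depend on $C_0$. Since $m\ge C_0$, we may assume that $m$ is large. The use of a stable subset and of a zonotope follows \cite{CFP}.

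\subsection{A stable subset}
Let $s=\lfloor\sqrt m\rfloor$. For $Y\subset A$, let $\sigma(Y)$ be the size of the $s$-fold sumset of $Y\cup\{0\}$, so that $1\le\sigma(Y)\le m^4$. Start with $Y=A$. Whenever $Y$ has a subset $Y'$ with $|Y'|\ge|Y|/4$ and $\sigma(Y')\le m^{-1/4}\sigma(Y)$, replace $Y$ by $Y'$. After at most $16$ steps we stop at a set $A_*$ of size $m_*\ge4^{-16}m$.

Apply Lemma \ref{lem:CFP} to $A_*$ and $s$. For each $a\in\hat A$, fix $\tilde a\in B$ with $\ell(\tilde a)=a$. We claim that
\begin{equation}\label{eq:span}
\text{any $m_*/4$ of the vectors $\tilde a$ span $\R^d$.}
\end{equation}
Suppose that the vectors $\tilde a$ with $a\in Y'$ lie in a proper subspace. On this subspace some coordinate $i_0$ is determined by the others. Hence
$$\sigma(Y')\le\prod_{i\ne i_0}(sw_i+1)\ll|B'|/s\le\sigma(A_*)/s .$$
By the choice of $A_*$, this forces $|Y'|<m_*/4$, proving \eqref{eq:span}.

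\subsection{The convex body}
Let $B_0=\prod_i[-w_i,w_i]$. We have $x_0+\ell(B')\subset S_{A'}\cup\{0\}$ for some integer $x_0$. Since $0\in B'$, the number $x_0$ is a sum of at most $s$ elements of $A'$. Thus $x_0=\ell(x^*)$ for some $x^*\in sB_0\cap\Z^d$.

Let $y_0\in2sB_0$ be the centre of the box $x^*+B'$. The convex hull of this box contains $y_0+(c_0s/3)B_0$. So $\ell$ lies between $0$ and $sN$ on $y_0+(c_0s/3)B_0$, and it maps the lattice points of this set into $S_{A'}\cup\{0\}$.

Let $A''=\hat A\setminus A'$, so that $|A''|\ge0.9m_*$, and define
$$D_1=\sum_{a\in A''}[-\tfrac12,\tfrac12]\,\tilde a,\qquad D=D_1+\frac{c_0s}4B_0,\qquad y=y_0+\frac12\sum_{a\in A''}\tilde a .$$
Then $y\in(8/c_0)D$, and $0\le\ell\le2mN$ on $y+D$.

A lattice point of $y+D$ has the form $y_0+u+\sum_{a\in A''}\theta_a\tilde a$, with $u\in(c_0s/4)B_0$ and $0\le\theta_a\le1$. By Fact \ref{fact:convex}(c), we can make every $\theta_a$ equal to $0$ or $1$ at the cost of changing $u$ by an element of $dB_0$. Then $y_0+u$ is a lattice point of $y_0+(c_0s/3)B_0$. This proves (i).

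By \eqref{eq:span}, $D_1$ is a convex body. For every linear form $f$ we have $\max_{D_1}f=\frac12\sum_{a\in A''}|f(\tilde a)|$. So Fact \ref{fact:convex}(b) gives $\sum_{a\in A''}\|\tilde a\|_{D_1}\le2d$. At least half of these $\tilde a$ therefore have norm at most $4d/|A''|$. Using \eqref{eq:span} again, we conclude that
\begin{equation}\label{eq:points}
\begin{gathered}
\text{the lattice points of $O(1/m)D$ span $\R^d$,}\\
\text{and $\ell$ takes $\gg m$ values on them.}
\end{gathered}
\end{equation}

\subsection{Rank reduction}
Suppose that (iv) fails, and let $u\in D$ be a primitive lattice vector with $\ell(u)=0$. Let $\pi$ be the quotient map $\R^d\to\R^d/\R u$. Replace $\Z^d,D,y$ by $\pi(\Z^d)\cong\Z^{d-1}$, $\pi(D)/2$ and $\pi(y)$.

Each lattice point of $\pi(y+D/2)$ lifts to a lattice point of $y+D$, so (i) is preserved. The bounds on $y$ and $\ell$, and property \eqref{eq:points}, are preserved up to constants. After fewer than $d_0$ such steps (iv) holds, and $d\ge1$ by \eqref{eq:points}.

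Now \eqref{eq:points} and Fact \ref{fact:convex}(a) give $\vol D\gg m^{d+1}$. On the other hand, $\ell$ is injective on $(D/2)\cap\Z^d$ by (iv), and $|\ell|\le\ell(y)\ll mN$ on $D$. So Fact \ref{fact:convex}(a) also gives $\vol D\ll mN$. Hence $m^d\ll N\le m^3/C_0^3$, which forces $d\le2$ when $C_0$ is large. \qed

\section{Proof of Lemma \ref{lem:bilinear}}\label{sec:bilinear}

We may assume that $Q$ is large. Put $\Xi=Q/q\ge1$. For a rational number $x$ with denominator coprime to $q$, let $\langle x\rangle\in[0,q)$ be its residue modulo $q$, and put
$$e_*(x)=e\Big(\frac{-c\langle x\rangle+cx}q\Big).$$
Then $e_*(x+x')=e_*(x)e_*(x')$. Since $\bar q/h+\bar h/q\equiv1/(qh)\pmod1$, we have $e(c\bar q/h)=e_*(1/h)$. Throughout this section $p$ and $n$ are coprime to $q$.

Let $\Sigma$ be the sum in the lemma, and let $s$ be the largest integer with $(2P)^{2s}\le Q$. Then $1\le s\le(\log Q)^{2/3}$, so $s<P$ and $(16s)^s=Q^{o(1)}$. Also $P^s\ge Q^{0.49-o(1)}$.

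Apply H\"older's inequality in $n$, and then the Cauchy--Schwarz inequality in $(p_1,\dots,p_s)$. For some $\beta_n'$ of modulus $1$, this gives
$$|\Sigma|^{2s}\le(2N)^{2s-2}P^s\sum_{p_1,\dots,p_s}\ \sum_{n,n'}\beta'_n\overline{\beta'_{n'}}\,e_*(xy),\qquad x=\sum_{i=1}^s\frac1{p_i},\quad y=\frac1n-\frac1{n'}.$$
We have $e_*(xy)=e(\mathbf x\cdot\mathbf y)$, where $\mathbf x=(\langle x\rangle/q,\,x)$ and $\mathbf y=(\langle-cy\rangle,\,cy/q)$. Lemma \ref{lem:dls}, with $X_1=1$, $Y_1=q$, $X_2=s/P$ and $Y_2=P\Xi$, now gives
\begin{equation}\label{eq:dls}
|\Sigma|^{4s}\ll(2N)^{4s-4}P^{2s}\,sQ\,\mathcal N_1\mathcal N_2 .
\end{equation}

\emph{Estimate for $\mathcal N_1$.} A pair counted by $\mathcal N_1$ has $x\equiv x'\pmod q$ and $|x-x'|\le1/(2P\Xi)$. The integer $(x-x')\prod_i p_ip_i'$ is then a multiple of $q$ of absolute value less than $q$. So $x=x'$. As $s<P$, the two tuples of primes agree up to order. Hence $\mathcal N_1\le s!\,P^s$.

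\smallskip
\emph{Estimate for $\mathcal N_2$.} A pair counted by $\mathcal N_2$ has $y\equiv y'\pmod q$ and
$$|y-y'|\le\frac1N\min\Big(1,\frac1{\Xi-1}\Big)\le\frac2{N\Xi}.$$
So it suffices to count the $n_1,\dots,n_4\in(N,2N]$ with
\begin{equation}\label{eq:energy}
\frac1{n_1}+\frac1{n_2}\equiv\rho\pmod q,\qquad\Big|\frac1{n_1}+\frac1{n_2}-\rho\Big|\le\frac2{N\Xi},\qquad\text{where }\rho=\frac1{n_3}+\frac1{n_4}.
\end{equation}
Once $n_1,n_3,n_4$ are given, $n_2$ lies in one class modulo $q$ and in an interval of length $O(N/\Xi)$. So it has $O(1)$ possible values. The same is true with $n_1$ and $n_2$ interchanged.

Fix $n_3,n_4$. By Minkowski's theorem there are integers $(u,w)\ne(0,0)$ with
$$w\rho\equiv u\pmod q,\qquad|w|\le\sqrt{QN},\qquad|w\rho-u|\le\Xi^{-1}\sqrt{Q/N}.$$
For any solution of \eqref{eq:energy}, the integer $t=w(n_1+n_2)-un_1n_2$ is divisible by $q$ and is $O(qN^{3/2}Q^{-1/2})$. So it has $O(N^{3/2}Q^{-1/2})$ possible values. Moreover
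$$(un_1-w)(un_2-w)=w^2-ut .$$
If $u\ne0$, each $t$ therefore gives $O(Q^\ep)$ solutions. This follows from the divisor bound when $w^2\ne ut$. When $w^2=ut$, one of $n_1,n_2$ equals $w/u$, and the other has $O(1)$ values.

If $u=0$, then $q\mid w(n_3+n_4)$ and $0<|w|\le\sqrt{QN}/\Xi$. Thus $(q,n_3+n_4)\ge\sqrt{Q/N}$. There are $O(\tau(q)N^{5/2}Q^{-1/2})$ such pairs $n_3,n_4$, and each gives $O(N)$ solutions. In total,
$$\mathcal N_2\ll N^{7/2}Q^{-1/2+\ep}.$$

Substituting into \eqref{eq:dls}, we obtain
$$\Big(\frac{|\Sigma|}{PN}\Big)^{4s}\le Q^{1/2+o(1)}N^{-1/2}P^{-s}\le Q^{-0.23+o(1)}\le Q^{-1/5}\le P^{-2s/5}.$$
Taking $4s$-th roots proves the lemma. \qed

\section{Proof of Lemma \ref{lem:delta}}\label{sec:delta}

We may assume that $\ep<1$. For a finitely supported signed measure $\nu$ on $\R$ and $u\in\R$, define
$$\|\nu\|_u=\sup\Big\{\Big|\int W\,d\nu\Big|\ :\ \int\big(|W(x)|^2+|W'(x)|^2\big)e^{|x-u|}\,dx\le1\Big\}.$$
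This is the dual of a Hilbert space norm, so it comes from an inner product. With $\delta_x$ the point mass at $x$, we have
$$\|\nu*\delta_x\|_u=\|\nu\|_{u-x},\qquad\|\nu\|_u\le e^{|u-u'|/2}\|\nu\|_{u'},\qquad\|\delta_0\|_u\ll e^{-|u|/2}.$$

Let $q\ge6$ be an even integer with $3^{2/q}-1\le\ep/4$; in particular $2/q\le\ep/4$. Implied constants may depend on $q$. For $2\le j\le q$ put
$$\nu_n=\sum_{r\mid n}\chi(r)\delta_{\log r},\qquad M_j(n)=\int\|\nu_n\|_u^j\,du,\qquad L(n)=M_q(n)^{2/q}.$$
Then $\Delta(n,\chi)^2\ll L(n)$. For coprime $n,n'$, the triangle inequality gives
\begin{equation}\label{eq:triangle}
M_j(nn')\le\tau(n')^jM_j(n).
\end{equation}

If $p\nmid n$, then $\nu_{np}=\nu_n+\xi_p\epsilon_p\,\nu_n*\delta_{\log p}$. By the parallelogram law, the average of $M_2(np)$ over $\epsilon_p$ is at most $2M_2(n)$. Using \eqref{eq:triangle} for higher powers of $p$, we get
\begin{equation}\label{eq:M2}
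\E M_2(\bn_y)\ll\prod_{p\le y}\big(1+p^{-1}+O(p^{-2})\big)\ll\log y .
\end{equation}

Let $\theta=\ep/1000$, let $y$ be large in terms of $\ep$, and define $y'$ by $\log y'=e^\theta\log y$. Then $\sigma:=\sum_{y<p\le y'}1/p$ lies in $[\theta/2,2\theta]$. Condition on $n=\bn_y$ and on the signs at the primes up to $y$. Write $n'=\bn_{y'}/\bn_y$.

Suppose first that $n'$ is a prime $p$, an event of probability at most $\sigma$. Conditionally on this event, $p$ takes each value with probability $1/(\sigma p)$. By Chebyshev's estimate, $\log p$ lies in any given unit interval with probability $O(1/\log y)$. Hence, uniformly in $u$,
$$\E\|\nu_n\|_{u-\log p}^j\ll M_j(n)/\log y .$$
In any inner product space,
$$\tfrac12\big(\|a+b\|^q+\|a-b\|^q\big)\le\|a\|^q+\|b\|^q+2^q\big(\|a\|^{q-2}\|b\|^2+\|a\|^2\|b\|^{q-2}\big).$$
Indeed, for given $\|a\|$ and $\|b\|$, the left side is largest when $a$ and $b$ are parallel. Averaging over $\epsilon_p$ and $p$ therefore gives
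$$\E M_q(np)\le2M_q(n)+O\big(M_2(n)M_{q-2}(n)/\log y\big).$$
H\"older's inequality gives $M_{q-2}\le M_2^{2/(q-2)}M_q^{(q-4)/(q-2)}$. So by Young's inequality the error term is at most $M_q(n)+O((\log y)^{1-q/2}M_2(n)^{q/2})$. By concavity,
$$\E L(np)\le3^{2/q}L(n)+O\big((\log y)^{2/q-1}M_2(n)\big).$$

By \eqref{eq:triangle}, the event $\Omega(n')\ge2$ contributes at most $\sum_{a\ge2}(4\sigma)^aL(n)\le32\sigma^2L(n)$ to the expectation of $L(nn')$. Removing the conditioning and using \eqref{eq:M2}, we find
\begin{align*}
\E L(\bn_{y'})&\le(1+\ep\sigma/4+32\sigma^2)\,\E L(\bn_y)+O\big((\log y)^{2/q}\big)\\
&\le e^{\ep\theta}\,\E L(\bn_y)+O\big((\log y)^{\ep/2}\big).
\end{align*}
So the ratio $\E L(\bn_y)/(\log y)^\ep$ increases by at most $O((\log y)^{-\ep/2})$ when $y$ is replaced by $y'$. These increments form a convergent geometric series. For bounded $y$ the ratio is bounded, by \eqref{eq:triangle}. Hence it is bounded for all $y$. \qed

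\section{Proof of Lemma \ref{lem:main}}\label{sec:main}

Replacing $\kappa$ by $\delta\kappa$, we may assume that $\kappa\le\delta$. We write $k=k(v)$ and $b=b(v)$; these are coprime for $v\in V$. By \eqref{eq:sizes}, we have $k_1k_2\ne0$ and $I\ge X^{0.49}$. Each term of the inner sum in \eqref{eq:main} is $O(1)$.

\subsection{Moments of the divisor function}
For a set $\mathcal P$ of primes, let $k_{\mathcal P}$ be the largest divisor of $k$ composed of primes in $\mathcal P$.

\begin{proposition}\label{prop:moments}
For every positive integer $A$,
$$\sum_{v\in V}\tau(k_{\mathcal P})^A\ll_AIJ\exp\Big((2^A-1)\sum_{p\in\mathcal P,\ p\le X^4}\frac1p\Big).$$
\end{proposition}

\begin{proof}
We may assume that all primes in $\mathcal P$ are at most $X^4$. Let $f(k)=\tau(k_{\mathcal P})^A$ and $\beta=2^A-1$. Fix $j$ and put $g=(j,k_1)$. Then $f(k)\le f(g)f(k/g)$. As $i$ varies, $k/g$ lies in a reduced class modulo $|k_1|/g$ and in an interval of length $3I|k_1|/g$. By Lemma \ref{lem:shiu}, the sum over $i$ is
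$$\ll IF(g)\prod_{p\in\mathcal P,\ p\nmid k_1}\Big(1+\frac\beta p\Big),\qquad\text{where }F(g)=f(g)\prod_{p\in\mathcal P,\ p\mid g}\Big(1+\frac\beta p\Big).$$
Write $F=1*F_0$. Then $F_0$ is non-negative and multiplicative, and it is supported on products of primes in $\mathcal P$. For such primes, $F_0(p)=\beta+O(1/p)$ and $F_0(p^a)\ll(a+1)^A$. Hence
$$\sum_{1\le|j|\le J}F((j,k_1))\le2J\sum_{u\mid k_1}\frac{F_0(u)}u\ll J\prod_{p\in\mathcal P,\ p\mid k_1}\Big(1+\frac\beta p\Big).$$
Combining the two estimates proves the proposition.
\end{proof}

In particular, the left side of \eqref{eq:main} is $O(IJ\log X)$. This is enough when $\kappa\le(\log X)^{-1/2}$. From now on we assume that
\begin{equation}\label{eq:kappa}
(\log X)^{-1/2}<\kappa\le\delta .
\end{equation}

\subsection{The case $J\le X^{\kappa/100}$}
Here we need no cancellation in \eqref{eq:main}. Call $h\in[X]$ \emph{exceptional} if $h\le\kappa X$ or if $h$ has no prime factor in $(X^\kappa,X^\delta]$. By Lemma \ref{lem:shiu} there are $O(\kappa X)$ exceptional numbers. So the terms in which $k/r$ is exceptional contribute $O(\kappa MX)$. It remains to count the pairs $(v,h)$ with $h\mid k$ and $h\in[X]$ not exceptional.

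Such an $h$ can be written as $pn$ with $P<p\le2P$ and $N<n\le2N$. Here $P=2^aX^\kappa\le X^\delta$ for an integer $a\ge0$, and $N$ is a power of $2$ with $\kappa X/4\le PN\le X$. Fix $P$ and $N$.

Let $g=(h,k_1)$. If $h\mid k$, then $g\mid j$, so $g\le J<p$. Thus $p\nmid k_1$, and $n=gn'$ with $(n',k_1/g)=1$. The condition $h\mid k$ then says that
$$\frac i{pn'}\equiv-\vartheta\pmod1,\qquad\text{where }\vartheta=\frac{(j/g)\,k_2\,\overline{k_1/g}}{pn'}.$$
Put $\beta=Ig/(PN)$. The number of admissible $i$ is at most the number of integers within distance $\beta$ of $\vartheta$. Fix a Schwartz function $\phi\ge1_{[-1,1]}$ with $\widehat\phi$ supported in $[-1,1]$. By Poisson summation, the number of admissible $i$ is at most
\begin{equation}\label{eq:count}
\beta\sum_{|l|\le1/\beta}\widehat\phi(l\beta)\,e(l\vartheta).
\end{equation}
We sum \eqref{eq:count} over $j$, over $g\mid(j,k_1)$, and over $p$ and $n'$ as above.

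The number $n$ determines $g=(n,k_1)$, and at most $2J/g$ values of $j$ are divisible by $g$. So the terms with $l=0$ contribute $O(IJ/\log P)$. Summed over $P$ and $N$, this is $O(IJ\log^2(1/\kappa))$.

Now fix $j$, $g$ and $l\ne0$, and write $ljk_2/k_1=c/q$ in lowest terms with $q\ge1$. Then $e(l\vartheta)=e(c\bar q/(pn'))$, and
$$|k_1|/|lj|\le q\le|k_1|,\qquad|k_2|\le|c|\le|ljk_2| .$$
By \eqref{eq:sizes} we have $X^{1-2\delta}\le I\le X^{1+\delta}$, so $|lj|\le X^{3\delta}$. It follows from \eqref{eq:sizes} that
$$X^{2-6\delta}\le q+\frac{|c|}{PN/g}\le X^{2+7\delta},\qquad X^{1-3\delta}\le N/g\le X .$$
Also $\exp(\sqrt{\log X})\le P\le X^\delta$ by \eqref{eq:kappa}. So Lemma \ref{lem:bilinear} applies to the sum over $p$ and $n'$, and bounds it by $O(X^{1-\kappa/10})$.

Since $\beta\sum_{l\ne0}|\widehat\phi(l\beta)|\ll1$, the terms with $l\ne0$ contribute in total
$$\ll J^2(\log X)^2X^{1-\kappa/10}\ll\kappa X .$$
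This proves \eqref{eq:main} in the present case.

\subsection{The case $J>X^{\kappa/100}$}
For integers $t\ge0$, put $y_t=\exp(e^t)$. Let $n[t]$ be the largest divisor of $n$ composed of odd primes at most $y_t$; thus $n[0]=1$. Put $Y=J^{1/4}$ and $t_0=\lceil1000\log(1/\kappa)\rceil$, and let $t_1$ be the largest integer with $y_{t_1}\le Y$. Then $e^{t_1}\gg\kappa\log X$.

Call $h\in[X]$ \emph{typical} if $\Omega(h[s])\ge0.95s$ for all integers $s\in(t_0,t_1]$. Applying Lemma \ref{lem:shiu} to $h\mapsto0.95^{\Omega(h[s])}$, we see that the number of other $h\in[X]$ is
\begin{equation}\label{eq:atypical}
\ll X\sum_{s>t_0}0.95^{-0.95s}e^{-0.05s}\ll X\sum_{s>t_0}e^{-s/1000}\ll\kappa X .
\end{equation}

Say that an integer $s\ge1$ is \emph{irregular} for $n$ if at least one of the following holds.
\begin{itemize}
\item[(a)] $\Omega(n[s])>1.05s$.
\item[(b)] There are coprime $u,u'$ with $uu'\mid n[s]$, $\Omega(uu')\le s/5$ and $1/4\le u/u'\le4$, such that $uu'$ has a prime factor larger than $y_{s-1}$.
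\end{itemize}
Fix $0\le t\le t_1$. Let $s(n)$ be the largest $s\in(t_0,t]$ which is irregular for $n$, and let $s(n)=\min(t_0,t)$ if there is none. Put
$$F_t(n,\chi)=\Delta\big(n[s(n)],\chi\big).$$

\begin{proposition}\label{prop:model}
In the random model, $\E\,F_t(\bn_{y_t},\chi)^{5/3}\ll\kappa^{-1/10}$.
\end{proposition}

\begin{proof}
We first show that each $s\le t$ is irregular with probability $O(e^{-s/1000})$. Since $\E\,1.05^{\Omega(\bn_{y_s})}\ll e^{0.05s}$, event (a) has probability
$$\ll1.05^{-1.05s}e^{0.05s}\le e^{-s/1000}.$$
In (b) we may assume that $u=pu_1$ with $p>y_{s-1}$. The probability that $uu'\mid\bn_{y_s}$ is $1/(uu')$. For given $u_1,u'$, the prime $p$ lies within a factor $4$ of $u'/u_1$, so the sum of $1/p$ is $O(e^{-s})$. Summing over $u_1,u'$ composed of primes at most $y_s$, we see that (b) has probability
$$\ll e^{-s}\sum_{u_1,u'}\frac{4^{s/5-\Omega(u_1u')}}{u_1u'}\ll e^{-s}\,4^{s/5}e^{s/2}\le e^{-s/5}.$$

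Now split according to the value of $s(\bn_{y_t})$, and use H\"older's inequality and Lemma \ref{lem:delta} with $\ep=10^{-4}$. This gives
$$\E\,F_t^{5/3}\ll e^{\ep t_0}+\sum_{s>t_0}e^{-s/6000}e^{\ep s}\ll\kappa^{-1/10}.\qedhere$$
\end{proof}

The next proposition relates $F_t$ to the sum we want to bound. For each of the four characters $\chi_8$ modulo $8$, put $\chi_v(r)=\chi_8(r)\leg{db}r$ for odd $r$.

\begin{proposition}\label{prop:pointwise}
Let $v\in V$ and $0\le t\le t_1$. The inner sum in \eqref{eq:main} is
$$\ll\tau(k/k[t])\sum_{\chi_8}F_t(k[t],\chi_v)+\#\{r\mid k:\ R/2\le r\le2R,\ k/r\text{ is not typical}\}.$$
\end{proposition}

\begin{proof}
Let $n=k[t]$, and write $r=r_1r_2$ with $r_1\mid n$ and $r_2\mid k/n$. Fix $r_2$ coprime to $d$. By \eqref{eq:gauss}, the weight $1_{(r,d)=1}G(db,r)/\sqrt r$ is a linear combination of the four functions $\chi_v(r_1)$, with bounded coefficients. So it suffices to bound $\sum_{r_1\mid n}\chi_v(r_1)W_v(\log r_1r_2)$.

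Call $r_1$ \emph{good} if $R/2\le r_1r_2\le2R$ and $h=k/(r_1r_2)$ is typical. We claim that all good $r_1$ have the same part composed of primes larger than $y_{s(n)}$.

Suppose that two good divisors $r_1,r_1'$ violate this. Put $u=r_1/(r_1,r_1')$ and $u'=r_1'/(r_1,r_1')$. The largest prime factor of $uu'$ lies in $(y_{s-1},y_s]$ for some $s$ with $s(n)<s\le t$. Then $s>t_0$, and $s$ is not irregular for $n$. Since $h[s]=n[s]/r_1[s]$, we have
$$\Omega(u)\le\Omega(r_1[s])=\Omega(n[s])-\Omega(h[s])\le1.05s-0.95s=s/10 .$$
The same bound holds for $u'$. But now $u,u'$ satisfy (b), a contradiction. This proves the claim.

Let $r_3$ be the common part given by the claim (take $r_3=1$ if no $r_1$ is good). The terms with $r_1=r_0r_3$, where $r_0$ runs over \emph{all} divisors of $n[s(n)]$, have a sum of modulus at most $F_t(n,\chi_v)$. In every other non-zero term, $k/r$ is not typical. Summing over $r_2$ proves the proposition.
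\end{proof}

We now compare $V$ with the random model.

\begin{proposition}\label{prop:transfer}
For $0\le t\le t_1$ and each $\chi_8$,
$$\sum_{v\in V,\ k[t]\le Y}F_t(k[t],\chi_v)^{5/3}\ll\kappa^{-1/10}IJ .$$
\end{proposition}

\begin{proof}
Fix $n\le Y$ with $n=n[t]$, and fix signs $\epsilon_p$ for $p\mid n$. We count the $v\in V$ with $k[t]=n$ and $\leg bp=\epsilon_p$ for all $p\mid n$. Since $v\mapsto(k,b)$ is unimodular, these $v$ lie in $\varphi(n)2^{-\omega(n)}$ classes of $\Z^2$ modulo $n$.

Consider one class, and let $u\le Y^2$ be square-free and coprime to $n$. The number of points of the class in $[-I,I]\times[-J,J]$ with $u\mid k$ is $4IJ/(n^2u)+O(I/n)$. We sift by the odd primes $p\le y_t$ not dividing $n$. As $J/n\ge Y^3$, Selberg's sieve (see \cite[Chapter 6]{IK}) leaves $O(IJn^{-2}\prod(1-1/p))$ points, the product being over the sifting primes. So the count is
$$\ll\frac{IJ}{2^{\omega(n)}n}\prod_{2<p\le y_t}\Big(1-\frac1p\Big).$$
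This is $IJ$ times the probability that $\bn_{y_t}=n$ with the given signs. Now apply Proposition \ref{prop:model} with $\xi_p=\chi_8(p)\leg dp$.
\end{proof}

To finish, we split off the small prime factors of $k$ in the manner of Erd\H os \cite{Erdos52}. Let $V_t$ be the set of $v\in V$ for which $t$ is the largest integer in $[0,t_1]$ with $k[t]\le Y$. These sets partition $V$.

Let $\mathcal P_s$ be the set of primes in $(y_{s-1},y_s]$. Then
$$\log k[t+1]\le\sum_{s=1}^{t+1}e^s\,\tau(k_{\mathcal P_s}).$$
By Proposition \ref{prop:moments} and Minkowski's inequality, $\sum_{v\in V}(\log k[t+1])^{60}\ll e^{60t}IJ$. If $t<t_1$ and $v\in V_t$, then $\log k[t+1]>\log Y\ge e^{t_1}$. Hence, for all $0\le t\le t_1$,
$$|V_t|\ll e^{-60(t_1-t)}IJ .$$
Proposition \ref{prop:moments} also gives
$$\sum_{v\in V}\tau(k/k[t])^3\ll IJ\,(e^{-t}\log X)^7\ll IJ\,(e^{t_1-t}/\kappa)^7 .$$
Combine these two bounds with Proposition \ref{prop:transfer}, using H\"older's inequality with exponents $15$, $3$ and $5/3$. We obtain
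$$\sum_{v\in V_t}\tau(k/k[t])F_t(k[t],\chi_v)\ll IJ\,e^{-4(t_1-t)}(e^{t_1-t}/\kappa)^{7/3}\kappa^{-1/10}.$$
The sum of this over $t\le t_1$ is $O(\kappa^{-5/2}IJ)$. By \eqref{eq:atypical}, the last term in Proposition \ref{prop:pointwise} contributes $O(\kappa MX)$ in total. This proves \eqref{eq:main}. \qed

\section{Proof of Lemma \ref{lem:frac}}\label{sec:frac}

Implied constants in this section may depend on $\eta$, but not on $K$. Fix smooth non-negative functions $f$ and $w$ of integral $1$, supported in $[-\eta,\eta]$ and $[1,1+\eta]$ respectively. It suffices to show that
$$\mathcal N:=H\sum_{z,b\in\Z}w(z/Z)\,f\big(H(\alpha z^2-b)-\gamma\big)>0 .$$
Put $S(\theta)=\sum_zw(z/Z)e(\theta z^2)$ and $F(\xi)=\widehat f(\xi)e(-\gamma\xi)$. Poisson summation in $b$ gives
\begin{equation}\label{eq:N}
\mathcal N=Z+O(1)+2\operatorname{Re}\sum_{h\ge1}F(h/H)S(h\alpha).
\end{equation}

\subsection{The Weyl sums}
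Fix a smooth $\psi\ge0$, supported in $[1/2,2]$, with $\sum_{a\in\Z}\psi(2^ax)=1$ for $x>0$. The letters $\lambda$ and $\rho$ will run over $1,2,4,\dots$. Put $\Psi(x)=\sum_\lambda\psi(\lambda x)$, which equals $1$ on $(0,1]$ and $0$ on $[2,\infty)$. The function $\tilde w(\xi)=\int w(x)e(\xi x^2)\,dx$ is a Schwartz function, because $w$ is supported away from $0$.

\begin{proposition}\label{prop:theta}
Uniformly for real $\theta$,
$$S(\theta)=Z\sum_{r\ge1}\Psi(r/Z)\sum_{\substack{a\in\Z\\(a,r)=1}}\frac{G(a,r)}r\,\tilde w\big(Z^2(\theta-a/r)\big)+O(\sqrt Z).$$
\end{proposition}

\begin{proof}
By Dirichlet's theorem, $\theta=a_0/r_0+\beta$ with $(a_0,r_0)=1$, $r_0\le8Z$ and $|\beta|\le1/(8Zr_0)$. Poisson summation gives
$$S(\theta)=\frac Z{r_0}\sum_{l\in\Z}G(a_0,l;r_0)\int w(x)\,e(Z^2\beta x^2-lZx/r_0)\,dx .$$
For $l\ne0$, the derivative of the phase has modulus at least $|l|Z/(2r_0)$. Two integrations by parts bound the integral by $O((r_0/lZ)^2)$, so these terms contribute $O(\sqrt Z)$. If $r_0\le Z$, the term $l=0$ is the term of $a_0/r_0$ in the proposition. If $r_0>Z$, both of these terms are $O(\sqrt Z)$.

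Any other fraction $a/r$ with $r\le2Z$ satisfies $|\theta-a/r|\ge3/(4rr_0)\gg1/(rZ)$. So for $R\le r<2R$, the corresponding numbers $Z^2(\theta-a/r)$ have modulus $\gg Z/R$. They are also spaced $\gg1$ apart. These fractions therefore contribute $O(ZR^{-1/2}\cdot R/Z)=O(\sqrt R)$. Summing over dyadic $R\le2Z$ finishes the proof.
\end{proof}

Insert this into \eqref{eq:N}. The error terms contribute $O(H\sqrt Z)=O(K^{-1/2}Z)$.

In the main terms, put $d=(h,a)$, $k=hr/d$ and $b=a/d$. This is a bijection from the triples $(h,r,a)$ to the quadruples $(k,b,r,d)$ with $k,d\ge1$, $(k,b)=1$, $r\mid k$ and $(r,d)=1$. The vectors
$$v=\big(k/Z^2,\ H(k\alpha-b)\big),\qquad(k,b)\in\Z^2,$$
form a lattice of determinant $H/Z^2$. Let $\Phi(x_1,x_2)=F(x_1)\tilde w(x_2)$. This is a Schwartz function, with bounds uniform in $\gamma$. We obtain $\mathcal N/Z=1+2\operatorname{Re}E+O(K^{-1/2})$, where
\begin{equation}\label{eq:E}
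E=\sum_{\substack{v\text{ primitive}\\k\ge1}}\ \sum_{d\ge1}\ \sum_{\substack{r\mid k\\(r,d)=1}}\frac{G(db,r)}r\,\Psi(r/Z)\,\Phi\Big(\frac{dZ^2}{rH}\,v\Big).
\end{equation}
It remains to show that $E\ll K^{-c}$ for some absolute $c>0$.

Choose a reduced basis $v_1,v_2$ of the lattice, corresponding to $(k_1,b_1)$ and $(k_2,b_2)$, with $k_1\ge0$. Thus $|v_1|\le|v_2|$, and the angle between the two vectors lies in $[\pi/3,2\pi/3]$. Write $v=iv_1+jv_2$. Let $E_0$ and $E_1$ be the parts of \eqref{eq:E} with $j=0$ and $j\ne0$.

\subsection{Estimate for $E_0$}
Only $v=v_1$ can occur, and only if $k_1\ge1$. Put $L=Z^2|v_1|/H$. By \eqref{eq:dioph} we have $L\ge KH$, so $k_1\le HL\le L^2/K$. With $\Phi_1(x)=\Phi(xv_1/|v_1|)$,
$$|E_0|\le\sum_{r\mid k_1}\frac1r\,\Big|\sum_{(d,r)=1}G(db_1,r)\,\Phi_1(dL/r)\Big| .$$

Suppose that the odd part of $r$ is not a square. By \eqref{eq:gauss}, the function $d\mapsto1_{(d,r)=1}G(db_1,r)/\sqrt r$ is a combination of at most four non-principal characters of modulus at most $8r$, with bounded coefficients. By \eqref{eq:burgess} and partial summation, this $r$ contributes
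$$\ll r^{-1/2}(r/L)^{1/2}r^{3/16+\ep}\ll L^{-1/8+2\ep}.$$

Now suppose that $r=2^\nu s^2$ with $s$ odd. The number of $d\le x$ coprime to $s$ is at most $x\varphi(s)/s+\min(x,\tau(s))$. Bounding the minimum by $(x\tau(s))^{1/2}$, we see that this $r$ contributes
$$\ll2^{\nu/2}\varphi(s)/L+\tau(s)^{1/2}L^{-1/2}.$$
Let $s_0$ be the largest odd integer with $s_0^2\mid k_1$. Since $\sum_{s\mid s_0}\varphi(s)=s_0$, the first of these terms sums to $O(\sqrt{k_1}/L)=O(K^{-1/2})$.

There are $O(L^\ep)$ divisors $r$ in all. Hence $E_0\ll K^{-1/9}$.

\subsection{Estimate for $E_1$}
We split $E_1$ into pieces $E(\lambda,d,\rho)$. In such a piece $d$ is fixed, and $\Psi(r/Z)$ is replaced by $\psi(r/R)$ with $R=Z/\lambda$. The vector $v$ runs over the set $V$ of primitive vectors with $k\ge1$ and $j\ne0$ for which $\rho$ is the least power of $2$ satisfying
$$|v|\le U:=\frac{\rho H}{\lambda dZ}.$$
Then
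$$E(\lambda,d,\rho)=R^{-1/2}\sum_{v\in V}\ \sum_{\substack{r\mid k\\(r,d)=1}}\frac{G(db,r)}{\sqrt r}\,W_v(\log r),$$
where
$$W_v(\log x)=\psi(x/R)\,(R/x)^{1/2}\,\Phi\Big(\frac{dZ^2}{xH}\,v\Big).$$
If $\rho>1$, the argument of $\Phi$ has length $\asymp\rho$ on the support of $W_v$. So in all cases $|W_v|,|W_v'|\ll\rho^{-10}$.

Every $v\in V$ has $|i|\le I:=2U/|v_1|$ and $1\le|j|\le J:=2U/|v_2|$. We may therefore assume that $1\le J\le I$. Since the basis is reduced,
\begin{equation}\label{eq:IJ}
IJ\asymp\frac{U^2Z^2}H=\frac{\rho^2H}{\lambda^2d^2},\qquad|k_1|I+|k_2|J\asymp UZ^2=\frac{\rho HZ}{\lambda d}.
\end{equation}

The divisor bound gives
$$E(\lambda,d,\rho)\ll Z^\ep HZ^{-1/2}\lambda^{-3/2}d^{-2}\rho^{-7}.$$
Let $\delta'=\delta/100$. If $H\le Z^{1/2-\delta'}$, this shows that $E_1\ll Z^{-\delta'/4}$. In any case, it shows that the pieces with $\lambda d\rho>Z^{\delta'}$ contribute $O(Z^{-\delta'/4})$. As $Z\ge K$, these bounds are acceptable.

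So assume that $Z^{1/2-\delta'}\le H\le Z^{1/2}$ and $\lambda d\rho\le Z^{\delta'}$. Put $X=2\rho H/d$. For large $K$, the conditions \eqref{eq:sizes} follow from \eqref{eq:IJ}. If $v\in V$, $r\mid k$ and $R/2\le r\le2R$, then $h=k/r$ satisfies $h\le2UZ^2/R=X$ and
$$\Big|h\alpha-\frac br\Big|\le\frac{2U}{HR}\le\frac{2\rho}{Z^2}.$$
The fractions $b/r$ are reduced and have denominators at most $2Z$. So each $h$ arises from $O(\rho)$ pairs $(v,r)$.

We may now apply Lemma \ref{lem:main}, with $M\ll\rho$ and $\kappa=\lambda^{-4/7}d^{-2/7}$. It gives
$$E(\lambda,d,\rho)\ll\rho^{-10}\Big(\frac\lambda Z\Big)^{1/2}\Big(\kappa^{-5/2}\frac{\rho^2H}{\lambda^2d^2}+\kappa\frac{\rho^2H}d\Big)\ll\frac H{\sqrt Z}\,\lambda^{-1/14}d^{-9/7}\rho^{-8}.$$
Since $\lambda$ and $\rho$ are powers of $2$, the sum over $\lambda,d,\rho$ is $O(H/\sqrt Z)=O(K^{-1/2})$.

Thus $\mathcal N/Z=1+O(K^{-c})$, which is positive when $K$ is large. \qed

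\section{Proof of Theorem \ref{thm:p}: the rank one case}\label{sec:one}

Let $C$ be large, and let $A\subset[n/p]$ with $m=|A|\ge Cn^{1/3}$. Apply Lemma \ref{lem:structure} with $N=n/p$. By (iii) and (iv), $\ell$ is not zero. After a unimodular change of coordinates we have $\ell(x)=gx_1$, with $g$ a positive integer. Put $q=pg$.

It suffices to find a lattice point $x\in y+D$ with $x_1=qz^2$ for some integer $z\ge1$. Indeed, (i) then gives $p(gz)^2=\ell(x)\in S_A$. By (ii), the first coordinate $y_1$ of $y$ satisfies
\begin{equation}\label{eq:qy}
qy_1=p\,\ell(y)\le C_0mn\le C_0m^4/C^3 .
\end{equation}

Suppose that $d=1$, and write $D=[-L,L]$. By (ii) and (iii), we have $y_1\ge L\ge m^2/(2C_0)$. For large $C$, \eqref{eq:qy} gives $qy_1\le L^2/9$, and hence $q\le L/9$. The positive integer $z=\lceil\sqrt{y_1/q}\,\rceil$ then satisfies
$$y_1\le qz^2\le y_1+2\sqrt{qy_1}+q\le y_1+L .$$
So $qz^2\in y+D$, as required.

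\section{Proof of Theorem \ref{thm:p}: the rank two case}\label{sec:two}

We keep the notation of the previous section, and suppose that $d=2$. Let $U$ be the maximum of $x_1$ on $D$, attained at a point $(U,\theta U)$. Let $1/H$ be the largest $x_2$ with $(0,x_2)\in D$. By (iv), $H>1$. By convexity and symmetry,
\begin{equation}\label{eq:sandwich}
\Big\{|x_1|\le\frac U2,\ |x_2-\theta x_1|\le\frac1{2H}\Big\}\subset D\subset\Big\{|x_1|\le U,\ |x_2-\theta x_1|\le\frac2H\Big\}.
\end{equation}
Put
$$Z=\sqrt{y_1/q},\qquad\alpha=q\theta,\qquad\gamma=H(\theta y_1-y_2),\qquad\eta=\frac1{6C_0}.$$
From (ii) and $y\in C_0D$ we get $U\le y_1\le C_0U$ and $|\gamma|\le2C_0$. Let $K$ be the constant of Lemma \ref{lem:frac} for this $\eta$. We check the remaining hypotheses of that lemma, with implied constants independent of $C$.

By (iii) and \eqref{eq:sandwich}, we have $m^3\ll\vol D\ll y_1/H$. Together with \eqref{eq:qy}, this gives
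$$\frac{qH}m\ll\frac{qy_1}{m^4}\ll C^{-3},\qquad\frac{H^2}Z\ll\frac{(qy_1)^{3/2}}{m^6}\ll C^{-9/2}.$$
In particular $Z\ge KH^2$ when $C$ is large.

Suppose that \eqref{eq:dioph} fails, so that $|k\alpha-b|\le KH/Z^2$ for some integers $b$ and $1\le k\le KH^2$. Let $u=(qk,b)$. By (iii), there is a lattice point $u'\in(C_0/m)D$ which is not parallel to $u$. Computing the determinant in the coordinates $x_1$ and $x_2-\theta x_1$, we find
$$1\le|\det(u,u')|\le qKH^2\cdot\frac{2C_0}{mH}+\frac{KH}{Z^2}\cdot\frac{C_0U}m\le3C_0K\,\frac{qH}m\ll C^{-3}.$$
This is impossible for large $C$. So \eqref{eq:dioph} holds.

Lemma \ref{lem:frac} now provides integers $z\in[Z,(1+\eta)Z]$ and $b$ with $|\alpha z^2-b-\gamma/H|\le\eta/H$. The lattice point $x=(qz^2,b)$ satisfies
$$0\le x_1-y_1\le3\eta y_1\le\frac U2,\qquad|(x_2-y_2)-\theta(x_1-y_1)|\le\frac\eta H\le\frac1{2H}.$$
By \eqref{eq:sandwich}, $x\in y+D$. This completes the proof of Theorem \ref{thm:p}, and with it the proof of Theorem \ref{thm:1}. \qed

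\end{document}
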